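\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Dom{\mathcal D}
\def\Exp{\mathcal E}
\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\minus{\backslash}
\def\set#1{\{#1\}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Differential operators without maximal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a selfadjoint magnetic Schr\"odinger operator with smooth coefficients in the plane whose semigroup is bounded and analytic on every $L^p$, $1<p<\infty$, and which has maximal regularity only for $p=2$. We also obtain a sectorial Schr\"odinger operator on $L^2$ with no bounded $H^\infty$-calculus, and an explicit parabolic boundary value problem with constant coefficients that lacks maximal regularity.
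\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that a differential operator can generate an analytic semigroup on $L^p$ and still fail to have maximal regularity. The main example is scalar and selfadjoint, and its principal part is the Laplacian. In Theorem \ref{Main} we find smooth real functions $b$ and $V$ for which
\begin{equation}\label{TheOperator}
A=D_x^2+(D_y-b(x))^2+V(x,y),\qquad D=-i\partial,
\end{equation}
has the following properties. For every $p\in(1,\infty)$ the minimal and maximal domains of $A$ in $L^p(\R^2)$ agree, and $-A$ generates a bounded analytic semigroup. However, $A$ has maximal regularity only if $p=2$.

Maximal regularity means that the solution of $u'+Au=f$, $u(0)=0$, has $u'$ and $Au$ in $L^q(0,T;L^p)$ whenever $f$ is in that space. It is the standard linear estimate behind the theory of quasilinear parabolic equations. In a Hilbert space it is a consequence of the analyticity of the semigroup, by de Simon \cite{dS}, and Brezis asked whether the same is true in $L^p$. Kalton and Lancien \cite{KL} proved that it is not. Fackler \cite{F1} made their examples explicit and showed that maximal regularity need not pass from $L^2$ to $L^p$ for consistent semigroups. These operators are multipliers with respect to conditional Schauder decompositions. The sectorial operators in Hilbert space without bounded $H^\infty$-calculus, found by McIntosh-Yagi \cite{MY} and Baillon-Cl\'ement \cite{BC}, are similarly abstract. Accounts of all this are given in \cite{F2} and in \cite[Chapters 10 and 17]{HNVW}. It left open the question of whether either phenomenon occurs for a differential operator.

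The earlier results on autonomous differential operators that we know of all point in the positive direction. Maximal regularity holds when the semigroup is contractive on $L^1$ and $L^\infty$ (Lamberton \cite{La}), when it has Gaussian bounds (Hieber-Pr\"uss \cite{HP}), and for parameter-elliptic boundary value problems (Denk-Hieber-Pr\"uss \cite{DHP}). For cone operators see Schrohe-Seiler \cite{SS}. The counterexamples in divergence form of Bechtel-Mooney-Veraar \cite{BMV} concern a different question, since their coefficients depend on time.

Our use of dilations follows, and our use of projections resembles, the work of Gil, Krainer, and Mendoza \cite{GKM} on elliptic cone operators. They split the resolvent into an analytic part and a geometric part. The latter is a projection $\pi_{\mathcal V,\mathcal W}$ on $\mathcal V$ along $\mathcal W$ in a finite dimensional space, where $\mathcal V$ comes from the kernel of the operator. Conjugating with an isometric dilation group, they reduce minimal growth of the resolvent to a uniform bound for these projections. Such a criterion looks at the projections one at a time, whereas maximal regularity requires a bound for many of them at once. We exploit this difference. In \cite{GKM} the projections are determined by the domain of the operator. Here we prescribe them by means of the potential.

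\medskip
The contents of the sections are as follows.

Section \ref{sec-Conventions} fixes the terminology and records the known consequences of maximal regularity and of a bounded $H^\infty$-calculus that we are going to contradict.

The finite dimensional geometry is in Section \ref{sec-Chains}. A pair of complementary flags gives a chain of projections $S_j$, and these are approximate values of $\lambda(M+\lambda)^{-1}$ for a suitable matrix $M$. We exhibit chains of orthogonal projections that are uniformly bounded on all $\ell^p$ but satisfy no uniform square function estimate unless $p=2$.

The model operator, studied in Section \ref{sec-Model}, is the Landau Hamiltonian $L$, shifted so that its lowest eigenvalue is $0$. Its resolvent is
\begin{equation*}
(L+\lambda)^{-1}=\lambda^{-1}P+Q(\lambda),
\end{equation*}
where $P$ is the projection on the kernel and $Q(\lambda)$ stays bounded near $0$. The kernel contains uniformly complemented copies of $\ell^p_N$, and any matrix acting on one of them is close to $PWP$ for some potential $W$. A dilation turns a strong magnetic field into a large multiple of $L$, which suppresses $Q(\lambda)$. In Section \ref{sec-ModelResolvents} we deduce that the perturbed model operator inherits the resolvent bound of the matrix, however large $W$ may be.

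In Section \ref{sec-Resolvents} infinitely many perturbed models are joined by a slowly increasing magnetic field. The outcome, Theorem \ref{Realization}, is that every uniformly bounded sequence of chains can be found in the resolvent of a single operator \eqref{TheOperator}. Besides Theorem \ref{Main} this gives Theorem \ref{Hilbert}: if $V$ is allowed to be complex, then $A$ can be sectorial on $L^2(\R^2)$ without having a bounded $H^\infty$-calculus.

The potentials just mentioned are not explicit, so we close in Section \ref{sec-BVP} with an example that is. The problem
\begin{equation}\label{TheBVP}
\partial_tu=\Delta u\ \text{ in }x>0,\qquad \partial_tw=\partial_y^6w\ \text{ and }\ u=-\partial_y^2w\ \text{ on }x=0
\end{equation}
is governed by a bounded analytic semigroup on $L^{3/2}(\R^2_+)\oplus L^{3/2}(\R)$, and it does not have maximal regularity. The proof again rests on splitting off the part of the resolvent with values in the kernel and following it under dilations.

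\section{Terminology and known criteria}
\label{sec-Conventions}

We write $\|\cdot\|_p$ for the norm of an element of an $L^p$ space and for the norm of an operator between two such spaces. The space $\C^N$ with the $p$-norm is $\ell^p_N$. A point of $\R^2$ is $(x,y)$ or $z=x+iy$.

An angle $\theta\in(\pi/2,\pi)$ is fixed once and for all, and
\begin{equation*}
\Lambda=\set{re^{i\alpha}: r\geq 0,\ |\alpha|\leq\theta}.
\end{equation*}
If $\lambda\in\Lambda$ and $s\geq0$, then $\lambda+s\in\Lambda$ and
\begin{equation}\label{SectorInequality}
|\lambda+s|\geq c_\theta(|\lambda|+s),\qquad c_\theta=\cos(\theta/2).
\end{equation}

Let $A$ be a differential operator with smooth coefficients on $\R^2$ and let $1<p<\infty$. Its minimal domain $\Dom_{\min}$ in $L^p$ is the closure of $C_0^\infty(\R^2)$ in the graph norm, and $\Dom_{\max}=\set{u\in L^p:Au\in L^p}$. The operator $A$ on $\Dom_{\max}$ is the adjoint of the formal adjoint $A^\star$ taken with its minimal domain in $L^{p'}$.

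Now let $A$ be any closed densely defined operator in an $L^p$ space, $1<p<\infty$, such that $A+\lambda$ is invertible and
\begin{equation}\label{MinimalGrowth}
\|(A+\lambda)^{-1}\|_p\leq C/|\lambda|,\quad \lambda\in\Lambda\minus0.
\end{equation}
Then $A$ is sectorial, and $-A$ generates a bounded analytic semigroup. One says that $A$ has maximal regularity if for every $f\in L^q(0,T;L^p)$ the function $u(t)=\int_0^te^{-(t-s)A}f(s)\,ds$ has $Au\in L^q(0,T;L^p)$. This property does not depend on $q\in(1,\infty)$ or on $T\in(0,\infty)$. One says that $A$ has a bounded $H^\infty$-calculus if there is a sector $|\arg\zeta|<\sigma$, $\sigma<\pi$, such that $\|h(A)\|_p\leq C\sup|h|$ for all bounded holomorphic functions $h$ on it that decay like a power at $0$ and at $\infty$. Put
\begin{equation*}
F(\lambda)=\lambda(A+\lambda)^{-1}.
\end{equation*}

\begin{proposition}\label{Criteria}
Suppose that $A$ satisfies \eqref{MinimalGrowth}.
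\begin{enumerate}[$(i)$]
\item If $A$ has maximal regularity or a bounded $H^\infty$-calculus, then there is $C$ such that
\begin{equation}\label{SquareEstimate}
\Big\|\Big(\sum_j|F(\lambda_j)f_j|^2\Big)^{1/2}\Big\|_p\leq C\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
\end{equation}
for all finite families $\lambda_j\geq2$, $f_j\in L^p$.
\item If $A$ has a bounded $H^\infty$-calculus, then there is $C$ such that
\begin{equation}\label{SignEstimate}
\Big\|\sum_{j=1}^rs_j\big(F(\lambda_j)-F(\lambda_{j-1})\big)\Big\|_p\leq C
\end{equation}
for all $r$, all $0<\lambda_0<\dots<\lambda_r$, and all signs $s_j=\pm1$.
\end{enumerate}
\end{proposition}

These facts are known. If $A$ has maximal regularity, then $A+1$ has it on the half-line, see Dore \cite{Do}. By Weis \cite[Theorem 4.2]{We} the set $\set{\lambda(A+1+\lambda)^{-1}:\lambda>0}$ is then $R$-bounded, and in $L^p$ this gives \eqref{SquareEstimate}. A bounded $H^\infty$-calculus on $L^p$ implies the $R$-boundedness of $\set{F(\lambda):\lambda>0}$ by Kalton-Weis \cite[Theorem 5.3]{KW}. The operator in \eqref{SignEstimate} is $h(A)$ for a rational function $h$ that vanishes at $0$ and $\infty$ and satisfies $|h(\zeta)|\leq\int_0^\infty|\zeta|\,|\zeta+\lambda|^{-2}d\lambda$. This integral is bounded for $|\arg\zeta|<\sigma$.

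We shall also use the theorem of Marcinkiewicz and Zygmund, according to which a bounded operator between $L^p$ spaces extends to $\ell^2$-valued functions with the same norm.

In Sections \ref{sec-Chains} to \ref{sec-ModelResolvents}, and in Theorem \ref{Realization} and its proof, the constants $C$ and $c$ depend only on $\theta$ and on the number $K$ in the hypotheses. In particular they do not depend on $p$ or on the size of a matrix.

\section{Chains of projections}
\label{sec-Chains}

\begin{definition}
A chain in $\C^N$ is a sequence of matrices $0=S_0,S_1,\dotsc,S_r=I$ with $S_iS_j=S_{\min(i,j)}$ for all $i$, $j$. It is orthogonal if every $S_j$ is Hermitian.
\end{definition}

Thus $S_j=\pi_{\mathcal V_j,\mathcal W_j}$, where the spaces $\mathcal V_j$ increase, the spaces $\mathcal W_j$ decrease, and $\C^N=\mathcal V_j\oplus\mathcal W_j$. The first lemma is the usual construction of a sectorial multiplier, cf. \cite{BC,KL}.

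\begin{lemma}\label{ChainToMatrix}
Let $(S_j)_{j=0}^r$ be a chain and let $\eps>0$. There are a matrix $M$, Hermitian if the chain is orthogonal, and numbers $2\leq\lambda_0<\dots<\lambda_r$ such that, for all $p$,
\begin{gather*}
\|\lambda(M+\lambda)^{-1}\|_p\leq c_\theta^{-2}\max_j\|S_j\|_p,\quad\lambda\in\Lambda\minus0,\\
\|\lambda_j(M+1+\lambda_j)^{-1}-S_j\|_p\leq\eps,\quad j=0,\dotsc,r.
\end{gather*}
\end{lemma}

\begin{proof}
For $\varrho\geq2$ let $M=\sum_{j=1}^r\varrho^{2j}(S_j-S_{j-1})$ and $\lambda_j=\varrho^{2j+1}$. With $h(s)=\lambda/(s+\lambda)$, summation by parts gives
\begin{equation*}
\lambda(M+\lambda)^{-1}=h(\varrho^{2r})S_r+\sum_{j=1}^{r-1}\big(h(\varrho^{2j})-h(\varrho^{2j+2})\big)S_j.
\end{equation*}
The moduli of the coefficients add up to at most $\int_0^\infty|h'(s)|\,ds$, which is at most $c_\theta^{-2}$ by \eqref{SectorInequality}. As $\varrho\to\infty$, the number $\lambda_j/(\varrho^{2i}+1+\lambda_j)$ tends to $1$ if $i\leq j$ and to $0$ if $i>j$. So the second estimate holds for large $\varrho$.
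\end{proof}

The next lemma plays Rademacher functions against disjointly supported functions, as in \cite{KL,F1}. The particular arrangement makes the projections orthogonal and the bound independent of $p$.

\begin{lemma}\label{BadChain}
For every $n\geq1$ there is an orthogonal chain $(S_j)_{j=0}^{2n+1}$ with $\|S_j\|_p\leq4$ for all $j$ and $p$, and with the following property. For every $p$ there are nonzero vectors $\xi_1,\dotsc,\xi_n$ such that
\begin{equation*}
\Big\|\Big(\sum_{j=1}^n|S_{2j-1}\xi_j|^2\Big)^{1/2}\Big\|_p\geq\frac12\,n^{|1/2-1/p|}\Big\|\Big(\sum_{j=1}^n|\xi_j|^2\Big)^{1/2}\Big\|_p.
\end{equation*}
\end{lemma}

\begin{proof}
Give $\Omega=\set{-1,1}^n$ the counting measure and let $\omega_1,\dotsc,\omega_n$ be the coordinate functions. Let $\E_j$ be the operator that averages over the last $n-j$ coordinates, and let $\Delta_j=\E_j-\E_{j-1}$. The $\Delta_j$ are mutually orthogonal Hermitian projections with $\|\Delta_j\|_p\leq2$ and $\Delta_j\omega_j=\omega_j$.

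Regard a vector in $\C^N$, $N=(n+1)2^n$, as a tuple $f=(f_0,\dotsc,f_n)$ of functions on $\Omega$. For $0\leq j\leq n$ define
\begin{equation*}
S_{2j}f=\big((\E_j-\E_0)f_0,\Delta_1f_1,\dotsc,\Delta_jf_j,0,\dotsc,0\big).
\end{equation*}
For $1\leq j\leq n$ let $\Gamma_jf$ have the entry $\frac12\Delta_j(f_0+f_j)$ in the places $0$ and $j$, and zero elsewhere. Then $\Gamma_j$ is the orthogonal projection on a subspace of the range of $S_{2j}-S_{2j-2}$. Hence $S_{2j-1}=S_{2j-2}+\Gamma_j$ and $S_{2n+1}=I$ complete an orthogonal chain. Both $\|S_{2j}\|_p$ and $\|\Gamma_j\|_p$ are at most $2$.

Let $\xi_j'$ have $\omega_j$ in the place $0$ as its only nonzero entry, and let $\xi_j''$ have $\omega_j$ in the place $j$ as its only nonzero entry. Then
\begin{equation*}
S_{2j-1}\xi_j'=S_{2j-1}\xi_j''=\tfrac12(\xi_j'+\xi_j'').
\end{equation*}
The square functions of the families $(\xi_j')$ and $(\xi_j'')$ have disjoint supports, and their norms are $2^{n/p}n^{1/2}$ and $2^{n/p}n^{1/p}$. Take for $(\xi_j)$ the family with the smaller norm.
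\end{proof}

\section{The model operator}
\label{sec-Model}

Let $X_1=D_x$, $X_2=D_y-x$, and
\begin{equation*}
L=X_1^2+X_2^2-1.
\end{equation*}
Every positive constant magnetic field reduces to this one. Indeed, let $\beta(x)=B(x-x_0)+\beta_0$ with $B>0$ and $x_0$, $\beta_0\in\R$. The map
\begin{equation}\label{Kappa}
(\kappa u)(x,y)=B^{1/p}e^{i\beta_0y}\,u\big(B^{1/2}(x-x_0),B^{1/2}y\big)
\end{equation}
is an isometry of $L^p(\R^2)$ onto itself with $D_x\kappa=B^{1/2}\kappa X_1$ and $(D_y-\beta)\kappa=B^{1/2}\kappa X_2$. Therefore
\begin{equation}\label{Homogeneity}
D_x^2+(D_y-\beta(x))^2-B=\kappa\,(BL)\,\kappa^{-1}.
\end{equation}

By Mehler's formula, see \cite{AHS}, the kernel of $e^{-tL}$ for $\Re t>0$ is $e^{i\phi(z,z')}k_t(z-z')$, where
\begin{equation*}
\phi(z,z')=\tfrac12(x+x')(y-y'),\qquad k_t(z)=\frac{\exp(-\frac14|z|^2\coth t)}{2\pi(1-e^{-2t})}.
\end{equation*}
For $1<p<\infty$ this defines a strongly continuous semigroup on $L^p$ whose adjoint is the corresponding semigroup on $L^{p'}$. It preserves the Schwartz space, so that space, and with it $C_0^\infty$, is a core for the generator. We regard $L$ as an operator in $L^p$ with this domain. Replacing $k_t$ by $k_\infty(z)=(2\pi)^{-1}e^{-|z|^2/4}$ gives the kernel of the orthogonal projection $P$ on $\ker L$. It is bounded on every $L^p$, and $LP=0$.

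\begin{lemma}\label{ModelResolvent}
Let $1<p<\infty$ and $\lambda\in\Lambda\minus0$. Then
\begin{equation}\label{Splitting}
(L+\lambda)^{-1}=\lambda^{-1}P+Q(\lambda),\qquad \|Q(\lambda)\|_p\leq C/(1+|\lambda|),
\end{equation}
where $PQ(\lambda)=Q(\lambda)P=0$. Moreover,
\begin{equation}\label{ModelGradient}
\|X_i(L+\lambda)^{-1}\|_p\leq C\big(|\lambda|^{-1}+|\lambda|^{-1/2}\big),\quad i=1,2.
\end{equation}
\end{lemma}

\begin{proof}
In the sector $|\arg t|\leq\theta/2$ one has
\begin{equation*}
\Re\coth t\geq c(1+|t|^{-1}),\qquad |\coth t|+|1-e^{-2t}|^{-1}\leq C(1+|t|^{-1}),
\end{equation*}
and $|\coth t-1|\leq Ce^{-2\Re t}$ if $|t|\geq1$. Hence $\|k_t-k_\infty\|_1\leq Ce^{-c|t|}$ there. Applying $X_i$ to the kernel of $e^{-tL}$ multiplies it by a function of modulus at most $(1+|\coth t|)|z-z'|$. Young's inequality now gives
\begin{equation*}
\|e^{-tL}-P\|_p\leq Ce^{-c|t|},\qquad\|X_ie^{-tL}\|_p\leq C(1+|t|^{-1/2}).
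\end{equation*}
The resolvent is the integral of $e^{-\lambda t}e^{-tL}$ over the ray $\arg t=-\frac12\arg\lambda$, on which $\Re(\lambda t)\geq c_\theta|\lambda||t|$. Both estimates follow, with $Q(\lambda)$ the integral of $e^{-\lambda t}(e^{-tL}-P)$.
\end{proof}

We next look at $\ker L$. For $\zeta\in\C$ let
\begin{equation*}
e_\zeta(z)=(2\pi)^{-1/2}\exp\big(\tfrac i2xy-\tfrac14|z|^2+\tfrac12z\zeta\big).
\end{equation*}
This is an entire function of $\zeta$ with values in $L^1\cap L^\infty$. The kernel of $P$ can be written as
\begin{equation}\label{KernelOfP}
P(z,z')=(2\pi)^{-1/2}e^{-ix'y'/2-|z'|^2/4}\,e_{\overline{z'}}(z),
\end{equation}
so $Pe_\zeta=e_\zeta$.

\begin{lemma}\label{Embedding}
For every $N$ there is a linear map $J$ from $\C^N$ into the span of the $e_\zeta$ such that $J^*J=I$ and $\|J\|_p+\|J^*\|_p\leq C$ for $1\leq p\leq\infty$. Here $J^*$ is the Hilbert space adjoint.
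\end{lemma}

\begin{proof}
Let $g_\nu=e^{-4\nu^2}e_{4\nu}$ for $\nu=1,\dotsc,N$, so that $|g_\nu(z)|=(2\pi)^{-1/2}e^{-|z-4\nu|^2/4}$. Let $J_0\xi=\sum\xi_\nu g_\nu$. Both $\|g_\nu\|_1$ and $\|\sum_\nu|g_\nu|\|_\infty$ are bounded by absolute constants. By interpolation and duality the same is true of $\|J_0\|_p$ and $\|J_0^*\|_p$. Since $\int|g_\mu||g_\nu|=e^{-2(\mu-\nu)^2}$, the matrix $G=J_0^*J_0$ satisfies $\|G-I\|_p\leq1/2$ for all $p$. The binomial series gives $\|G^{-1/2}\|_p\leq\sqrt2$, and we take $J=J_0G^{-1/2}$.
\end{proof}

The following is a form of the density theorem for Toeplitz operators of Berger and Coburn \cite{BeCo}. We include the proof since we need the approximation in all $L^p$ simultaneously.

\begin{lemma}\label{Density}
Let $M$ be an $N\times N$ matrix and let $\delta>0$. There is $W\in C_0^\infty(\R^2)$, real if $M$ is Hermitian, such that $\|PWP-JMJ^*\|_p\leq\delta$ for all $p$.
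\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of integral operators $T$ with finite norm
\begin{equation*}
\max\Big(\operatorname*{ess\,sup}_z\int|T(z,z')|\,dz',\ \operatorname*{ess\,sup}_{z'}\int|T(z,z')|\,dz\Big).
\end{equation*}
This norm dominates $\|T\|_p$ and is unchanged on passing to $T^*$. The operator $\Psi(\zeta,\zeta')$ with kernel $e_\zeta(z)\overline{e_{\overline{\zeta'}}(z')}$ is an entire function $\C^2\to\mathcal B$, and \eqref{KernelOfP} gives
\begin{equation*}
PWP=\frac1{2\pi}\int_{\R^2}W(w)e^{-|w|^2/2}\,\Psi(\overline w,w)\,dw.
\end{equation*}
Suppose that $\Phi\in\mathcal B'$ annihilates $PWP$ for all $W\in C_0^\infty$. Then $\Phi(\Psi(\overline w,w))=0$ for all $w$. Applying $\partial_w^j\partial_{\overline w}^k$ at $w=0$ shows that all Taylor coefficients of $\Phi\circ\Psi$ vanish, so $\Phi\circ\Psi=0$. Since $JMJ^*$ is a linear combination of values of $\Psi$, the Hahn-Banach theorem provides $W$. If $M$ is Hermitian, then $\overline W$ serves equally well, and so does $\Re W$.
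\end{proof}

\section{Resolvents for perturbations of the model}
\label{sec-ModelResolvents}

That $PWP$ governs a perturbed Landau Hamiltonian near its lowest level is familiar from the $L^2$ theory, see for instance \cite{RW}. We need a version in $L^p$ whose constant does not involve $W$, because Lemma \ref{Density} gives no control of the size of the potential.

\begin{proposition}\label{OneBlock}
Let $\Exp\subset(1,\infty)$, let $\eps>0$, and let $M$ be a matrix such that $\|\lambda(M+\lambda)^{-1}\|_p\leq K$ for $\lambda\in\Lambda\minus0$ and $p\in\Exp$. There is $W\in C_0^\infty(\R^2)$, real if $M$ is Hermitian, with the following property. If $B\geq1$ is large enough and $H=BL+W+1$, then for all $\lambda\in\Lambda$ and $p\in\Exp$ the operator $H+\lambda$ is invertible in $L^p$, and
\begin{gather}
\|(H+\lambda)^{-1}\|_p\leq C/(1+|\lambda|),\label{BlockBound}\\
\|X_i(H+\lambda)^{-1}\|_p\leq C(1+\|W\|_\infty),\quad i=1,2,\label{BlockGradient}\\
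\|J^*(H+\lambda)^{-1}J-(M+1+\lambda)^{-1}\|_p\leq\eps/(1+|\lambda|).\label{BlockApprox}
\end{gather}
The estimates \eqref{BlockBound} and \eqref{BlockGradient} also hold for $H^\star$ in $L^{p'}$. For $W=0$ they hold for all $B\geq1$ and $1<p<\infty$.
\end{proposition}

\begin{proof}
Write $\mu=\lambda+1$, so that $\mu\in\Lambda$ and $|\mu|\geq c_\theta(1+|\lambda|)$. For $T=JMJ^*$ we have
\begin{equation*}
(T+\mu)^{-1}=J(M+\mu)^{-1}J^*+\mu^{-1}(I-JJ^*),
\end{equation*}
an operator of norm at most $C/|\mu|$. Choose $W$ by Lemma \ref{Density}. If $\delta$ is small enough, a Neumann series gives
\begin{equation}\label{ToeplitzResolvent}
\|(PWP+\mu)^{-1}\|_p\leq \frac{C}{|\mu|},\quad \|J^*(PWP+\mu)^{-1}J-(M+\mu)^{-1}\|_p\leq\frac{\eps}{2(1+|\lambda|)}.
\end{equation}
Fix such a $W$. Below, $C_W$ denotes constants that may also depend on $W$.

The operator $BL+PWP$ commutes with $P$. By \eqref{Splitting}, the inverse of $BL+PWP+\mu$ is
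\begin{equation*}
R=R'+R'',\qquad R'=(PWP+\mu)^{-1}P,\quad R''=B^{-1}Q(\mu/B),
\end{equation*}
and we have $\|R'\|_p\leq C/|\mu|$ and $\|R''\|_p\leq C/(B+|\mu|)$. The remaining part of the potential, $Z=W-PWP$, satisfies $PZP=0$. Since $R'=PR'P$, it follows that $R'ZR'=0$. Thus every nonzero term of $RZR$ contains a factor $R''$, and
\begin{equation*}
\|RZR\|_p\leq\frac{C_W}{B|\mu|},\qquad\|(ZR)^2\|_p\leq\frac{C_W}{B}.
\end{equation*}
For large $B$ the operator $H+\lambda=(I+ZR)(BL+PWP+\mu)$ is therefore invertible, with
\begin{equation*}
(H+\lambda)^{-1}=(R-RZR)\big(I-(ZR)^2\big)^{-1},\qquad\|(H+\lambda)^{-1}-R\|_p\leq\frac{C_W}{B|\mu|}.
\end{equation*}
This gives \eqref{BlockBound} once $B\geq C_W$. Since $RJ=(PWP+\mu)^{-1}J$, it also gives \eqref{BlockApprox} for large $B$, in view of \eqref{ToeplitzResolvent}.

By \eqref{ModelGradient},
\begin{equation*}
\|X_i(BL+\mu)^{-1}\|_p\leq C\big(|\mu|^{-1}+(B|\mu|)^{-1/2}\big)\leq C.
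\end{equation*}
So \eqref{BlockGradient} follows from \eqref{BlockBound} and the identity
\begin{equation*}
(H+\lambda)^{-1}=(BL+\mu)^{-1}\big(I-W(H+\lambda)^{-1}\big).
\end{equation*}
For $H^\star$ in $L^{p'}$ the estimate \eqref{BlockBound} holds by duality, and for $W=0$ it holds by \eqref{Splitting}. In both cases \eqref{BlockGradient} follows as before.
\end{proof}

\section{Resolvents in the plane}
\label{sec-Resolvents}

We can now state the main results.

\begin{theorem}\label{Main}
There are real functions $b\in C^\infty(\R)$ and $V\in C^\infty(\R^2)$ such that the operator \eqref{TheOperator} has the following properties.
\begin{enumerate}[$(i)$]
\item For $1<p<\infty$ its minimal and maximal domains in $L^p(\R^2)$ coincide, and
\begin{equation}\label{GlobalBound}
\|(A+\lambda)^{-1}\|_p\leq C/(1+|\lambda|),\quad\lambda\in\Lambda,
\end{equation}
with $C$ independent of $p$. The resolvents for different $p$ are consistent, and in $L^2$ the operator is selfadjoint and positive.
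\item If $p\ne2$, then $A$ has neither maximal regularity nor a bounded $H^\infty$-calculus in $L^p(\R^2)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Hilbert}
There are a real $b\in C^\infty(\R)$ and a complex $V\in C^\infty(\R^2)$ such that the operator \eqref{TheOperator} has $\Dom_{\min}=\Dom_{\max}$ in $L^2(\R^2)$, satisfies \eqref{GlobalBound} for $p=2$, and has no bounded $H^\infty$-calculus.
\end{theorem}

Both will be deduced from the next theorem. The idea of making a differential operator imitate a given matrix at the bottom of its spectrum goes back at least to Colin de Verdi\`ere \cite{CdV}.

\begin{theorem}\label{Realization}
Let $\Exp\subset(1,\infty)$. For each $n\geq1$ let $(S_{n,j})_{j=0}^{r_n}$ be a chain in $\C^{N_n}$, and suppose that $\|S_{n,j}\|_p\leq K$ for all $n$, $j$, and $p\in\Exp$. Then there are a real $b\in C^\infty(\R)$, a function $V\in C^\infty(\R^2)$, and numbers $2\leq\lambda_{n,0}<\dots<\lambda_{n,r_n}$ such that for every $p\in\Exp$ the operator \eqref{TheOperator} has the following properties.
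\begin{enumerate}[$(i)$]
\item $\Dom_{\min}=\Dom_{\max}$ in $L^p$, and \eqref{GlobalBound} holds. The resolvents for different $p\in\Exp$ are consistent.
\item There are operators $J_n:\ell^p_{N_n}\to L^p$ and $J_n':L^p\to\ell^p_{N_n}$ of norm at most $C$ such that
\begin{equation}\label{ChainsInResolvent}
\sum_{j=0}^{r_n}\|J_n'F(\lambda_{n,j})J_n-S_{n,j}\|_p\leq1,\quad n\geq1.
\end{equation}
\end{enumerate}
If all the chains are orthogonal, then $V$ can be taken real.
\end{theorem}

\begin{proof}
Let $\eps_n=1/(3r_n+3)$. Lemma \ref{ChainToMatrix}, applied to the $n$-th chain with $\eps=\eps_n$, gives $M_n$ and the $\lambda_{n,j}$. Proposition \ref{OneBlock}, applied to $M_n$ with the same $\eps$, gives $H_n=B_nL+W_n+1$. We may assume that $B_1\leq B_2\leq\dotsb$.

\emph{The coefficients.} These depend on lengths $1\leq d_1\leq d_2\leq\dotsb$ and on positive integers $m_n$, which will be chosen later. Divide the $x$-axis into $I_0=(-\infty,0]$ and consecutive intervals $I_1,I_2,\dotsc$, grouped in stages. The $n$-th stage consists of $5+m_n$ intervals of length $d_n$. Let $x_n$ be the midpoint of its third interval.

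Define $b$ by $b(0)=0$ and the following conditions. On $I_0$, $b'=B_1$. On the first five intervals of the $n$-th stage, $b'=B_n$. On the other $m_n$ intervals, $b'$ passes from $B_n$ to $B_{n+1}$ as a rescaled copy of a fixed smooth monotone step function. Thus $|b''|\leq CB_{n+1}/(m_nd_n)$ on the $n$-th stage. Put
\begin{equation*}
w_n(x,y)=W_n\big(B_n^{1/2}(x-x_n),B_n^{1/2}y\big),\qquad V=1-b'+\sum_nw_n.
\end{equation*}
We take $d_n$ so large that $\supp w_n$ lies over the interior of the third interval of the $n$-th stage. Then $V$ is smooth, and it is real if the chains are orthogonal.

\emph{The local models.} Let $b_k$ be the affine function tangent to $b$ at the right endpoint of $I_k$, and let
\begin{equation*}
A_k=D_x^2+(D_y-b_k(x))^2+1-b_k'+v_k.
\end{equation*}
Here $v_k=w_n$ if $I_k$ is the second, third, or fourth interval of the $n$-th stage, and $v_k=0$ otherwise. By \eqref{Homogeneity}, $A_k$ is conjugate by an isometry \eqref{Kappa} to $H_n$ in the first case, and to $b_k'L+1$ in the second.

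We say that $k$ belongs to $n$ if $I_{k-1}$ is part of the $n$-th stage. The indices $0$ and $1$ are taken to belong to $1$. If $k$ belongs to $n$, then $b_k'\leq B_{n+1}$. For $\lambda\in\Lambda$, Proposition \ref{OneBlock} shows that $R_k=(A_k+\lambda)^{-1}$ satisfies
\begin{equation}\label{LocalBounds}
\|R_k\|_p\leq\frac{C}{1+|\lambda|},\qquad\|D_xR_k\|_p+\|(D_y-b_k)R_k\|_p\leq C\gamma_n.
\end{equation}
The number $\gamma_n=B_{n+1}^{1/2}(1+\|W_n\|_\infty)$ does not depend on the parameters still to be chosen.

Let $\chi_k(x)$ be smooth with values in $[0,1]$, equal to $1$ on $I_k$, and supported in the union of $I_k$ and its neighbors. If $k$ belongs to $n$, the neighbors have length at least $d_n$, so we can arrange that $|\chi_k'|+|\chi_k''|\leq C/d_n$. Over $\supp\chi_k$ we have $\sum_\nu w_\nu=v_k$. We also have
\begin{equation}\label{Tangent}
|b-b_k|+|b'-b_k'|\leq C\tau_n\ \text{ on }\supp\chi_k,\qquad\tau_n=B_{n+1}d_n/m_n.
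\end{equation}
Indeed, $b=b_k$ on the part of $\supp\chi_k$ that lies outside the $n$-th stage, and the rest consists of at most three intervals of length $d_n$, to which Taylor's formula applies.

For $u\in C_0^\infty(\R^2)$ a direct computation gives $(A+\lambda)\chi_ku=(\chi_k+E_k)(A_k+\lambda)u$, where
\begin{multline*}
E_k=\big(-2i\chi_k'D_x-\chi_k''\big)R_k\\
+\chi_k\big(-2(b-b_k)(D_y-b_k)+(b-b_k)^2-(b'-b_k')\big)R_k.
\end{multline*}
By \eqref{LocalBounds} and \eqref{Tangent}, $\|E_k\|_p\leq C\gamma_n(d_n^{-1}+\tau_n+\tau_n^2)$. Since $C_0^\infty$ is a core for $A_k$, it follows that $\chi_kR_k$ maps $L^p$ into the minimal domain of $A$, and that
\begin{equation}\label{LocalParametrix}
(A+\lambda)\chi_kR_k=\chi_k+E_k.
\end{equation}
Let numbers $0<\eta_n\leq1/6$ be given. Taking first $d_n$ and then $m_n$ large, we obtain
\begin{equation}\label{SmallErrors}
\|E_k\|_p\leq\eta_n\quad\text{if $k$ belongs to $n$, }\lambda\in\Lambda,\ p\in\Exp.
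\end{equation}
We choose the parameters so that the same holds for the formal adjoints $A^\star$, $A_k^\star$ in $L^{p'}$, as Proposition \ref{OneBlock} allows.

\emph{The resolvent.} Let $1_k$ be the characteristic function of $I_k\times\R$, and define
\begin{equation*}
G=\sum_k\chi_kR_k1_k,\qquad E=\sum_kE_k1_k.
\end{equation*}
The $k$-th term of either sum takes values in functions supported over $\supp\chi_k$, and almost every point lies in at most three of these sets. Since $\sum_k\|1_kf\|_p^p=\|f\|_p^p$, both series converge strongly, and
\begin{equation*}
\|G\|_p\leq3\sup_k\|R_k\|_p,\qquad\|E\|_p\leq3\sup_k\|E_k\|_p\leq1/2.
\end{equation*}
By \eqref{LocalParametrix}, $G$ maps $L^p$ into $\Dom_{\min}$ and $(A+\lambda)G=I+E$. So $G(I+E)^{-1}$ is a right inverse of $A+\lambda$ with range in $\Dom_{\min}$.

For the same reason $A^\star+\overline\lambda$ maps its minimal domain onto $L^{p'}$, so $A+\lambda$ is injective on $\Dom_{\max}$. Consequently $\Dom_{\min}=\Dom_{\max}$ and
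\begin{equation*}
(A+\lambda)^{-1}=G(I+E)^{-1}.
\end{equation*}
All operators entering this formula are given by series and kernels that do not depend on $p$, so the resolvents are consistent. This proves $(i)$, with a constant in \eqref{GlobalBound} that is independent of the $\eta_n$.

\emph{The chains.} Let $I_k$ be the third interval of the $n$-th stage. Then $A_k=\kappa H_n\kappa^{-1}$, with $\kappa$ given by \eqref{Kappa} for $B=B_n$, $x_0=x_n$, $\beta_0=b(x_n)$. Let $J$ be the map of Lemma \ref{Embedding} for $N=N_n$, and put $J_n=\kappa J$ and $J_n'=J^*\kappa^{-1}$. The range of $J$ is a fixed finite dimensional space of Schwartz functions, and $\chi_k=1$ for $|x-x_n|\leq d_n/2$. When choosing $d_n$ we may therefore also require that
\begin{equation*}
\|(1-\chi_k)J_n\|_p+\|J_n'(1-\chi_k)\|_p\leq\eta_n\quad\text{for all }p.
\end{equation*}
From \eqref{LocalParametrix} we get
\begin{equation*}
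(A+\lambda)^{-1}-R_k=(A+\lambda)^{-1}(1-\chi_k-E_k)-(1-\chi_k)R_k.
\end{equation*}
Together with \eqref{GlobalBound}, \eqref{LocalBounds}, and \eqref{SmallErrors}, this yields
\begin{equation*}
\|J_n'(A+\lambda)^{-1}J_n-J^*(H_n+\lambda)^{-1}J\|_p\leq C\eta_n/(1+|\lambda|).
\end{equation*}
The constant depends only on $K$ and $\theta$, so we could have fixed $\eta_n$ at the outset with $C\eta_n\leq\eps_n$. By \eqref{BlockApprox} and Lemma \ref{ChainToMatrix}, each term in \eqref{ChainsInResolvent} is then at most $3\eps_n=1/(r_n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Apply Theorem \ref{Realization} with $\Exp=(1,\infty)$ to the chains of Lemma \ref{BadChain}. As $V$ is real and $\Dom_{\min}=\Dom_{\max}$, the operator is selfadjoint in $L^2$. It is positive because $A+\lambda$ is invertible for all $\lambda\geq0$. This proves $(i)$.

Suppose that $A$ has maximal regularity or a bounded $H^\infty$-calculus in $L^p$. Then \eqref{SquareEstimate} holds. By the Marcinkiewicz-Zygmund theorem, the matrices $J_n'F(\lambda_{n,j})J_n$ satisfy a square function estimate with a constant independent of $n$. By \eqref{ChainsInResolvent} and the triangle inequality, so do the $S_{n,j}$, with the constant increased by $1$. Lemma \ref{BadChain} shows that $n^{|1/2-1/p|}$ is bounded, so $p=2$.
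\end{proof}

\begin{proof}[Proof of Theorem \ref{Hilbert}]
Hilbert space has a conditional Schauder basis, by a theorem of Babenko, see \cite[Section 9.5]{AK}. Identify the span of its first $n$ vectors isometrically with $\ell^2_n$, and let $S_{n,0},\dotsc,S_{n,n}$ be the partial sum projections on that span. These chains are uniformly bounded. Since the basis is conditional, the norms of the operators $\sum_js_j(S_{n,j}-S_{n,j-1})$ are unbounded as $n$ and the signs $s_j$ vary. Apply Theorem \ref{Realization} with $\Exp=\set2$. In view of \eqref{ChainsInResolvent}, the estimate \eqref{SignEstimate} fails.
\end{proof}

\begin{remark}
The potential in Theorem \ref{Main} cannot be bounded below. If it were, then after adding a constant to $A$ the diamagnetic inequality would make the semigroup contractive on every $L^p$, and \cite{La} would give maximal regularity. In particular, contractivity in Lamberton's theorem cannot be weakened to a bound that is uniform in $t$ and $p$, even for selfadjoint Schr\"odinger operators. Our construction needs the magnetic field, and it says nothing about positivity preserving semigroups.
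\end{remark}

\section{A boundary value problem}
\label{sec-BVP}

Let $l$ and $m$ be integers with $0<m<l<2m$, and let $p=l/m$. Every rational $p\in(1,2)$ arises in this way. With $\R^2_+=\set{x>0}$, consider in $L^p(\R^2_+)\oplus L^p(\R)$ the operator
\begin{equation*}
A(u,w)=(-\Delta u,D_y^{2l}w)
\end{equation*}
with domain
\begin{equation*}
\Dom=\set{(u,w)\in W^{2,p}(\R^2_+)\oplus W^{2l,p}(\R):u|_{x=0}=D_y^mw}.
\end{equation*}
The case $l=3$, $m=2$ is \eqref{TheBVP}. In this section constants may depend on $l$ and $m$.

\begin{theorem}\label{Explicit}
The operator $-A$ with domain $\Dom$ generates a bounded analytic semigroup, and $A$ does not have maximal regularity.
\end{theorem}

\begin{proof}
Let $\lambda\in\Lambda\minus0$. The Dirichlet Laplacian $-\Delta_{\mathrm D}$ in $L^p(\R^2_+)$, with domain $W^{2,p}\cap W^{1,p}_0$, satisfies \eqref{MinimalGrowth}, see \cite{DHP}. Solutions of $(\lambda-\Delta)u=0$ are produced by the Poisson operator
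\begin{equation*}
(\K_\lambda h)(x,\cdot)=e^{-x\sqrt{\lambda+D_y^2}}\,h.
\end{equation*}
If $h\in W^{2,p}(\R)$, then $\K_\lambda h$ is the unique solution in $W^{2,p}(\R^2_+)$ with boundary value $h$. Since $2l-m\geq2$, the equation $(A+\lambda)(u,w)=(f,g)$ has exactly one solution in $\Dom$, namely
\begin{equation}\label{BVPResolvent}
w=(D_y^{2l}+\lambda)^{-1}g,\qquad u=(\lambda-\Delta_{\mathrm D})^{-1}f+\K_\lambda D_y^mw.
\end{equation}

The kernel of $\K_\lambda$ is $-2\partial_x$ applied to the fundamental solution of $\lambda-\Delta$. For $|\lambda|=1$ its modulus is at most $Cx|z|^{-2}e^{-c|z|}$, and the integral of this function in $y$ is at most $Ce^{-cx}$. So $\|\K_\lambda\|_p\leq C$ for $|\lambda|=1$. For these $\lambda$ the operators $D_y^j(D_y^{2l}+\lambda)^{-1}$, $0\leq j\leq2l$, are also uniformly bounded. Conjugating with dilations we get, for all $\lambda\in\Lambda\minus0$,
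\begin{equation*}
\|\K_\lambda\|_p\leq C|\lambda|^{-1/(2p)},\qquad\|D_y^j(D_y^{2l}+\lambda)^{-1}\|_p\leq C|\lambda|^{j/(2l)-1}.
\end{equation*}
Since $m/(2l)=1/(2p)$, the family
\begin{equation*}
T_\lambda=\lambda\K_\lambda D_y^m(D_y^{2l}+\lambda)^{-1}:L^p(\R)\to L^p(\R^2_+)
\end{equation*}
is uniformly bounded. By \eqref{BVPResolvent}, $A$ satisfies \eqref{MinimalGrowth}. In a reflexive space this implies that the domain is dense, so the first assertion follows.

Suppose that $A$ has maximal regularity. Then \eqref{SquareEstimate} holds, and hence so does the same estimate for the entry $T_\lambda$ of $F(\lambda)$. The symbol of $T_\lambda$ in the variable $y$ is
\begin{equation*}
\sigma_\lambda(x,\eta)=\frac{\lambda\eta^m}{\eta^{2l}+\lambda}\,e^{-x\sqrt{\lambda+\eta^2}}.
\end{equation*}
Fix $\psi\ne0$ with $\hat\psi\in C_0^\infty(\R)$. For $j=1,\dotsc,n$ let $\lambda_j=2^{2lj}$ and $g_j(y)=e^{i2^jy}\psi(\delta y)$. As $\delta\to0$,
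\begin{equation*}
|(T_{\lambda_j}g_j)(x,s/\delta)|\to|\sigma_{\lambda_j}(x,2^j)\psi(s)|
\end{equation*}
for all $x>0$ and $s\in\R$. The substitution $s=\delta y$ and Fatou's lemma therefore give
\begin{equation*}
\int_0^\infty\Big(\sum_{j=1}^n|\sigma_{\lambda_j}(x,2^j)|^2\Big)^{p/2}dx\leq Cn^{p/2}.
\end{equation*}
On the interval $2^{-lj-1}<x<2^{-lj}$ we have $\sigma_{\lambda_j}(x,2^j)\geq\frac12e^{-\sqrt2}\,2^{mj}$. These intervals are disjoint and $mp=l$, so the integral is at least $cn$. Since $p<2$, this is impossible for large $n$.
\end{proof}

\begin{remark}
Hummel \cite{Hu} observed that Poisson operators, normalized so as to be uniformly bounded, need not be $R$-bounded when $p<2$. In Theorem \ref{Explicit} the orders are matched so that a family of this kind becomes part of the resolvent of a sectorial operator. The positive results of Denk-Pr\"uss-Zacher \cite{DPZ} on dynamic boundary conditions are not in conflict with this, since there the data of the boundary equation are taken in trace spaces rather than in $L^p$.
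\end{remark}

\end{document}
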